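\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Sn}[1]{\mathrm{S}_{#1}}
\newcommand{\cov}[1]{\mathbf{Cov}(#1)}
\newcommand{\inv}[1]{\mathbf{Inv}(#1)}
\newcommand{\SU}{\mathrm{SU}(2)}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ct}{\mathbin{\lrcorner}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{On the degree of a covariant basis of binary forms}
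\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the invariant and covariant algebras of a binary form of order
$n$ are generated in degree $O(n)$. For an arbitrary system of binary forms of
orders at most $n$, they are generated in degree $O(n\log n)$, whatever the
number of forms. Both bounds are optimal up to a constant factor. They replace
the bound $n^6$ obtained by Jordan from Gordan's algorithm.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In 1868 Gordan~\cite{Gor} proved that the covariants of a binary form have a
finite basis. His proof is an algorithm, and it remains in use although
Hilbert~\cite{Hil} later extended the finiteness theorem by quite different
means. Olive~\cite{Oli} recast the algorithm in terms of equivariant
homomorphisms and graphs. He obtained from it minimal bases for the covariants
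of $\Sn6\oplus\Sn4$ and $\Sn6\oplus\Sn4\oplus\Sn2$, and for the invariants of
$\Sn8\oplus\Sn4\oplus\Sn4$. Lercier--Olive~\cite{LO} then treated the
covariants of the nonic and the decimic, and Shaska~\cite{Sha} recently applied
Gordan's theorem to $\Sn5\oplus\Sn3$.

The algorithm produces generators of much higher degree than necessary. For
$\Sn8\oplus\Sn4\oplus\Sn4$ it reaches degree $49$, while the minimal basis
of~\cite{Oli} stops at degree $11$. This raises the question of how the degree
of a minimal basis grows with the largest order $n$ of the forms.

Jordan~\cite{Jor} deduced from Gordan's method that degree $n^6$ and order
$2n^2$ always suffice; see Derksen--Kraft~\cite{DK} and
Kraft--Weyman~\cite{KW} for modern accounts. For the \emph{order}, the sharp
bound, about $n\log_2n$, was found by Young~\cite{You,GY}. For the
\emph{degree}, we know of no published improvement of Jordan's exponent.
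Derksen's polynomial bounds~\cite{Der}, which hold for every reductive group,
do not give one.

We determine here the order of growth of the degree. The results are
theorems~\ref{thm:one} and~\ref{thm:all}. They are summarized in
table~\ref{tab}, where $C$ is an absolute constant. The upper bounds hold for
both invariants and covariants. The lower bounds, which come from classical
examples, already hold for invariants.

\begin{table}[h]
\begin{tabular}{|l|c|c|c|}
\hline
Space of forms & Jordan & This paper & Lower bound\\ \hline
One form of order $n\ge3$ & $n^6$ & $Cn$ & $n-1$\\
Worst system of orders $\le n$ & $n^6$ & $Cn\log(2n)$ & $n(\log_2n-2)$\\ \hline
\end{tabular}
\smallskip
\caption{Largest degree in a minimal basis.}\label{tab}
\end{table}

As in Gordan's algorithm, we replace groups of atoms by their transvectants.
However, we follow a single tensor which annihilates all reducible invariants,
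and we choose transvectants that keep it nonzero. The main new step is an
analytic estimate: such a tensor has only $O(n)$ atoms if their orders are well
spread between $0$ and $n$. It may be compared with Szemer\'edi's
theorem~\cite{Sze}, according to which a zero-sum-free \emph{set} in an abelian
group is much smaller than a zero-sum-free sequence can be. Its proof uses an
alternating sum over permutations, in the manner of the trace identities of
Procesi and Razmyslov~\cite{Pro,Raz}, and a quantitative version of the
rearrangement lemma of Steinitz~\cite{Ste}. When the orders are not spread, a
recoupling argument either spreads them or divides $n$ by ten while dividing
the number of atoms only by about two.

Section~\ref{sec:frame} sets up the notation and introduces primitive tensors.
Section~\ref{sec:lean} treats atoms that admit only transvectants of small
index. The analytic estimate is proved in section~\ref{sec:many}, and the
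recoupling argument is given in section~\ref{sec:same}.
Section~\ref{sec:main} contains the two theorems. Two inequalities needed in
section~\ref{sec:many} are proved in the appendices.

\section{Mathematical framework}\label{sec:frame}

\subsection{Covariants of binary forms}

Let $G=\mathrm{SL}(2,\mathbb C)$ and let $\Sn k$ be the $G$-module of binary
forms of order $k$. A \emph{space of binary forms} is a finite direct sum
$V=\bigoplus\Sn{n_i}$. We assume $n_i\ge1$, since a summand $\Sn0$ only adds a
generator of degree one. We write
\[
\inv V=\mathbb C[V]^G,\qquad
\cov V=\mathbb C[V\oplus\mathbb C^2]^G\simeq\inv{V\oplus\Sn1}.
\]
The \emph{degree} and the \emph{order} of a covariant are its degrees on $V$
and on $\mathbb C^2$. In a bihomogeneous basis of $\cov V$, the elements of
order zero generate $\inv V$.

The letter $C$ denotes a positive constant which may change from line to line.
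It is absolute unless we say otherwise. Bounds on orders, such as $n$ and $m$,
are real numbers.

\subsection{Primitive tensors}

Let $\cA$ be a finite set with at least two elements, called \emph{atoms} as
in~\cite{Oli}. Each atom $a$ has an integer order $n_a\ge1$. For
$X\subset\cA$ put $E_X=\bigotimes_{a\in X}\Sn{n_a}$, with its usual
$\SU$-invariant Hermitian product. Let $\rho_X$ be the action of $G$ on $E_\cA$
through the factors in $X$. Let $\Pi_X^k$ be the orthogonal projector onto the
$\Sn k$-isotypic component of $\rho_X$, and let
\[
\Gamma_X=\sum_k k(k+2)\,\Pi_X^k
\]
be the Casimir operator. Projectors attached to nested or disjoint sets
commute.

\begin{defn}
Let $v\in E_\cA$ be a nonzero invariant tensor. The \emph{spectrum} of
$X\subset\cA$ is
\[
\Sp(X)=\{k:\ \Pi_X^kv\ne0\}.
\]
The tensor $v$ is \emph{primitive} if $0\notin\Sp(X)$ for every nonempty proper
subset $X$. We denote by $D(n)$ the largest number of atoms of a primitive
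tensor whose orders are all at most $n$, and we put $D(n)=0$ for $n<1$.
\end{defn}

Since $v$ is invariant, $\Sp(X)=\Sp(\cA\setminus X)$.

\begin{lem}\label{lem:polar}
Let $f\in\inv V$ be multihomogeneous of degree $d\geq 2$, and suppose that $f$
is not a polynomial in invariants of lower degree. Then there is a primitive
tensor with $d$ atoms, having one atom of order $n_i$ for each unit of the
degree of $f$ in the summand $\Sn{n_i}$. Moreover $D(n)$ is finite.
\end{lem}

\begin{proof}
The vector $\Pi_X^0v$ lies in $E_X^G\otimes E_{\cA\setminus X}^G$. Hence $v$ is
primitive exactly when it annihilates all products of two multilinear
invariants on complementary sets of atoms. The full polarization of $f$ is not
a sum of such products, as we see by restitution. This gives the first claim.

Conversely, a primitive tensor with $d$ atoms shows that
$\inv{\bigoplus_a\Sn{n_a}}$ needs a generator of degree $d$. By Weyl's
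polarization theorem~\cite{Weyl}, this algebra is generated by polarizations of
a finite basis of the invariants of $\bigoplus_{k\le n}\Sn k^{\oplus(k+1)}$.
So $d$ is bounded in terms of $n$.
\end{proof}

\subsection{Fusion of atoms}

If $k\ge1$ belongs to $\Sp(X)$, there is an equivariant map
$\pi:E_X\to\Sn k$ with $\pi v\ne0$. We regard $\pi v$ as an invariant tensor in
which $X$ has been replaced by one atom of order $k$, and we say that $X$ has
been \emph{fused}. The map $\pi$ commutes with the projectors of the sets that
contain $X$ or avoid $X$. Consequently:
\begin{itemize}
\item spectra can only shrink under fusion;
\item fusing a proper subset of a primitive tensor gives a primitive tensor;
\item if several fusions on disjoint sets give a nonzero tensor, so does any
subfamily of them.
\end{itemize}

We identify $E_X^*$ with the space $\cP_X$ of polynomials in variables $z_a$
$(a\in X)$ of degree at most $n_a$ in $z_a$. A \emph{covariant of $X$} is a
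homogeneous translation-invariant polynomial $p\in\cP_X$. If its polynomial
degree is $w$, it is a highest weight vector of order $k=\sum_Xn_a-2w$. The
differences $z_a-z_b$ are the classical brackets, that is, the edges of the
molecules of~\cite{Oli}.

The contraction $p\mapsto p\ct v$ is an equivariant map
$\cP_X\to E_{\cA\setminus X}$. Thus $k\in\Sp(X)$ if and only if $p\ct v\ne0$
for some covariant $p$ of order $k$, and for $k\ge1$ such a $p$ defines a
fusion. Finally, the elements of $\cP_{\{a,b\}}$ divisible by $(z_a-z_b)^j$
form the sum of the irreducible components of order at most $n_a+n_b-2j$.

\section{Atoms leaning on another atom}\label{sec:lean}

In this section $v$ is a nonzero invariant tensor.

\begin{defn}
A set $X$ \emph{leans on} an atom $b\notin X$ if
$\min\Sp(\{a,b\})>\max(n_a,n_b)$ for every $a\in X$. We then write
$\min\Sp(\{a,b\})=n_a+n_b-2e_a$, so that
\[
2e_a<\min(n_a,n_b).
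\]
\end{defn}

If all the orders in $X\cup\{b\}$ are at most $m$, then either $\Sp(\{a,b\})$
contains an integer $\le m$ for some $a\in X$, or $X$ leans on $b$. The next
lemma is an instance of the Kempf--Weyman geometric technique~\cite{Wey}.

\begin{lem}\label{lem:koszul}
Suppose that $X$ leans on $b$. If $p\in\cP_{X\cup\{b\}}$ lies in the ideal
generated by the $(z_a-z_b)^{e_a+1}$, then $p\ct v=0$. In particular
$\min\Sp(X\cup\{b\})>|X|$.
\end{lem}

\begin{proof}
View $z_b$ as a coordinate on $\mathbb P^1$. The polynomials divisible by
$(z_a-z_b)^{e_a+1}$ form a subbundle $L_a$ of $\cO\otimes\cP_{\{a\}}$, which is
a sum of copies of $\cO(-e_a-1)$. Let $Q_a$ be the quotient bundle. Take the
tensor product of the complexes $L_a\to\cO\otimes\cP_{\{a\}}$ and twist it by
$\cO(n_b)$. This gives an exact sequence
\[
\cdots\to K_2\to K_1\to K_0\to\cO(n_b)\otimes\bigotimes_aQ_a\to0,
\qquad H^0(K_0)=\cP_{X\cup\{b\}}.
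\]
The bundle $K_2$ is a sum of line bundles of degrees
$n_b-e_a-e_{a'}-2\ge-1$, so $H^1(K_2)=0$. Since $\mathbb P^1$ is a curve, $H^1$
also vanishes on the image of $K_2$.

Now $p$ maps to zero in the last bundle, so it comes from $H^0(K_1)$. In other
words $p=\sum p_a$, where $p_a\in\cP_{X\cup\{b\}}$ is divisible by
$(z_a-z_b)^{e_a+1}$. By the definition of $e_a$, each $p_a\ct v$ is zero.

A covariant is a polynomial in the $z_a-z_b$. It therefore lies in the ideal as
soon as its polynomial degree exceeds $\sum e_a$. Hence every element of
$\Sp(X\cup\{b\})$ is at least $n_b+\sum(n_a-2e_a)>|X|$.
\end{proof}

\begin{lem}\label{lem:pair}
Suppose that $X$ leans on $b$, and put $y_a=z_a-z_b$. There are a numbering
$1,\dots,s$ of $X$ and a covariant $p$ of $X\cup\{b\}$, of order
$\min\Sp(X\cup\{b\})$, such that $p\ct v\ne0$ and
\[
p=y_s^{\gamma}\prod_{j\le s/2}(z_{2j-1}-z_{2j})^{2\nu_j}\,q_j(y_{2j-1},y_{2j}),
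\qquad \gamma+\sum_j\deg q_j<\frac{n_b}2 .
\]
Here the $q_j$ are homogeneous, and $\gamma=0$ if $s$ is even.
\end{lem}

\begin{proof}
Let $w$ be the polynomial degree of the covariants of order
$\min\Sp(X\cup\{b\})$. Composing $p\mapsto p\ct v$ with a suitable linear form
gives a nonzero linear form $\phi$ on these covariants. By
lemma~\ref{lem:koszul}, we can extend $\phi$ to all forms of degree $w$ in the
$y_a$ so that it vanishes on the multiples of each $y_a^{e_a+1}$.

Choose the numbering, and a monomial $y^\alpha$ with $\phi(y^\alpha)\ne0$, so
that $\alpha$ is lexicographically as large as possible. Then
$\alpha_1\ge\alpha_2\ge\cdots$ and $\alpha_i\le e_i$. Moreover
\begin{equation}\label{eq:lex}
\phi(y^\beta)=0\quad\text{if }\beta_l=\alpha_l\text{ for all }l<i
\text{ and }\beta_l>\alpha_i\text{ for some }l\ge i.
\end{equation}

Fix $j$ and write $y=y_{2j-1}$, $y'=y_{2j}$, $\mu=\alpha_{2j-1}$,
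$\nu=\alpha_{2j}$ and $e=\min(\mu,e_{2j})$. Consider the forms
$(y-y')^{2\nu}q$, where $q$ has degree $\mu-\nu$ and has degree at most $e-\nu$
in $y'$. They make up a space of dimension $e-\nu+1$. Suppose that the
coefficients of $y'^{\,\nu},\dots,y'^{\,e}$ in such a form all vanish. Then it
has at most $2\nu$ monomials and a root of multiplicity at least $2\nu$ at
$y=y'$, so it is zero by the Vandermonde determinant. Hence there is a form
$\pi_j$ in this space for which these coefficients are $1,0,\dots,0$. Every
monomial of $\pi_j$ other than $y^\mu y'^{\,\nu}$ has an exponent greater than
$\mu$, or is divisible by $y'^{\,e_{2j}+1}$.

Put $p=y_s^\gamma\prod\pi_j$, with $\gamma=\alpha_s$ if $s$ is odd.
By~\eqref{eq:lex}, $\phi(p)=\phi(y^\alpha)\ne0$. The degree of $p$ in $z_i$ is
at most $2e_i<n_i$. Its degree in $z_b$ is at most
\[
\gamma+\sum_j(\alpha_{2j-1}-\alpha_{2j})\le\alpha_1<n_b/2 .
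\]
So $p$ belongs to $\cP_{X\cup\{b\}}$ and has the required form.
\end{proof}

Put $\Lambda(n)=2n\log_2(2n)$. The next lemma is a weak form of Young's
theorem~\cite{You,GY}, which we prove for completeness. The last step is the
classical argument on perpetuants~\cite{Str,KP}.

\begin{lem}\label{lem:young}
Let $Y$ be a set of atoms of orders at most $n$. Every covariant of $Y$ is a
linear combination of products of covariants of order at most $\Lambda(n)$,
each product being taken over a partition of $Y$.
\end{lem}

\begin{proof}
Let $F$ be a nonzero linear form on the covariants of $Y$ of order $\kappa$,
which vanishes on products of covariants of two complementary nonempty subsets.
By induction on $|Y|$, it is enough to show that $\kappa\le\Lambda(n)$. We may
assume $\kappa>2n$. We regard $F$ as an invariant tensor on $Y$ and one extra
atom of order $\kappa$.

Fuse pairs in $Y$ into atoms of order at most $n$ for as long as possible. The
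form $F$ still vanishes on products. At least three atoms of $Y$ remain, and no
pair has $0$ in its spectrum. At the end, the spectrum of every pair in $Y$
lies above $n$. So $Y\setminus\{b\}$ leans on $b$, for any chosen $b\in Y$.

By lemma~\ref{lem:pair}, we can fuse each pair $\{2j-1,2j\}$ by a transvectant
of index at least $2\nu_j$. If one atom is left unpaired, we fuse it with $b$.
We obtain $s'\ge|Y|/2$ atoms, with $s'\ge2$. Their covariants of order $\kappa$
have polynomial degree $w<n_b/2$, and their orders all exceed $w$. Thus every
translation-invariant form of degree $w$ is a covariant.

The function $t\mapsto F\big((\sum t_az_a)^w\big)$ is then a nonzero form of
degree $w$ on the space $\sum t_a=0$. It vanishes on each of the $2^{s'-1}-1$
hyperplanes $\sum_{a\in S}t_a=0$, because there $(\sum t_az_a)^w$ is a sum of
products. Hence $2^{s'-1}\le w+1\le n$, and
$\kappa\le n|Y|\le2ns'\le\Lambda(n)$.
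\end{proof}

\begin{prop}\label{prop:lean}
In a primitive tensor with orders at most $n$, a set $X$ leaning on an atom $b$
has at most $2\Lambda(n)+n+1$ elements.
\end{prop}

\begin{proof}
Take $p$ as in lemma~\ref{lem:pair}, and let $\kappa$ be its order. There are
$s'\ge(|X|-1-n)/2$ pairs for which $q_j$ is constant. Use the factors of $p$ to
fuse each of these pairs, and to fuse all the other atoms of $X\cup\{b\}$ into
one. We get atoms of positive orders $k_1,\dots,k_{s'+1}$ with sum $\kappa$. By
the minimality of $\kappa$, the spectrum of this family is $\{\kappa\}$.

The complementary set of atoms has the same spectrum. By
lemma~\ref{lem:young}, it can be fused into atoms of orders
$l_1,l_2,\ldots\le\Lambda(n)$ with sum $\kappa$. The resulting primitive tensor
lies in the product of the top components of the two families. It is therefore
a nonzero multiple of
\[
\int_{\SU}(gx)^{\otimes\kappa}\otimes(gy)^{\otimes\kappa}\,dg,
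\]
where $x,y$ is the standard basis of $\Sn1$. Consequently every multilinear
invariant that is a product of $\kappa$ brackets, each joining the two
families, is nonzero on this tensor.

We finish with Lambert's pigeonhole argument~\cite{Lam}. For $0\le i\le s'$,
subtract from $k_1+\dots+k_i$ the largest partial sum of the $l_j$ not
exceeding it. The differences lie in $\{0,\dots,\lfloor\Lambda(n)\rfloor-1\}$.
If $s'\ge\Lambda(n)$, two of them coincide. A nonempty proper subfamily of the
$k_i$ then has the same sum as a subfamily of the $l_j$. Joining these
subfamilies only to each other gives a reducible product of brackets, which
contradicts primitivity. Hence $s'<\Lambda(n)$.
\end{proof}

\section{Atoms of many different orders}\label{sec:many}

\begin{prop}\label{prop:many}
For every $A\ge1$ there is a constant $C_A$ with the following property. Let
$v$ be a primitive tensor with orders at most $n$. Let $I$ be a set of atoms
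such that
\begin{enumerate}
\item $|\cA|\le A|I|$ and $|I|\le n^2$;
\item all orders in $I$ are at least $n/A$;
\item each order occurs at most $A|I|/n$ times in $I$.
\end{enumerate}
Then $|I|\le C_An$.
\end{prop}

\begin{proof}
In this proof $C$ may depend on $A$. We may assume $\|v\|=1$ and
$|I|\ge\max(n,24)$. After removing at most $11$ elements from $I$ and doubling
$A$, we have $|I|=12r$ with $r\ge n/24$.

\emph{Random blocks.} Divide $\cA\setminus I$ into $2r$ fixed bundles, possibly
empty, each with at most $C$ atoms. Distribute $I$ uniformly at random among
them, six atoms to each. This gives $2r$ groups. The sum of the orders in each
group is at most some $N$ with $n\le N\le Cn$. Choose a uniformly random
sequence $B_1,\dots,B_r$ of distinct groups, and let $B_0$ be the union of the
other groups. For $\mathbf g=(g_0,\dots,g_r)\in\SU^{r+1}$ put
\[
Z(\mathbf g)=\EE\prod_{j=0}^r\rho_{B_j}(g_j).
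\]
All integrals below are taken for the Haar probability measure.

The sets $B_j\cap I$ are independent of the sets $B_j\setminus I$. So
$Z(\mathbf g)$ is the tensor product of an average of unitary operators on
$E_{\cA\setminus I}$ and of the corresponding average on $E_I$. Up to a unitary
factor, the second average is the sum $\Sigma(g_0^{-1}g_1,\dots,g_0^{-1}g_r)$
of lemma~\ref{lem:norm} divided by its number of terms, which is
\[
\frac{(12r)!}{(6r)!\,720^r}\ge r^{6r}.
\]
By (2) and (3), the quantity $\eta$ of that lemma is at most $Cr/n^2$.
Therefore
\begin{equation}\label{eq:Z}
\int\|Z(\mathbf g)\|\,d\mathbf g\le C^r\Big(\frac{\eta}{r}+\frac n{r^3}\Big)^r
\le\Big(\frac C{n^2}\Big)^r.
\end{equation}

\emph{A determinant.} Let $\chi_k$ be the character of $\Sn k$. Put
\[
\kappa=\sum_{k\ge0}e^{-k/N}(k+1)\chi_k,\qquad
\Theta_X=\int\kappa(g)\rho_X(g)\,dg=\sum_ke^{-k/N}\Pi_X^k.
\]
We have $1\le\kappa(1)\le Cn^3$. Let $\Delta(\mathbf g)$ be the determinant of
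the matrix $(M_{ij})_{0\le i,j\le r}$ given by
\[
M_{i0}=1,\qquad M_{ij}=\kappa(g_i^{-1}g_j)\quad(j\ge1).
\]
Let $f_i\in L^2(\SU)$ be the translate by $g_i$ of
$\sum e^{-k/2N}(k+1)\chi_k$. Then $M_{i0}=\av{f_i,1}$, while
$M_{ij}=\av{f_i,f_j}$ for $j\ge1$. The Gram--Hadamard inequality gives
\begin{equation}\label{eq:Delta}
|\Delta(\mathbf g)|\le\kappa(1)^{r+1}\le(Cn^3)^{r+1}.
\end{equation}

We now evaluate $\int\Delta(\mathbf g)\av{v,Z(\mathbf g)v}\,d\mathbf g$ by
expanding the determinant over the permutations $\sigma$ of $\{0,\dots,r\}$.

Suppose that $\sigma$ has a cycle $J$ not containing $0$. The product
$\prod M_{i\sigma(i)}$ is unchanged when all the $g_j$ with $j\in J$ are
multiplied on the left by the same element. So, for each choice of the blocks,
the integrated operator has its range in that of $\Pi_X^0$, where
$X=\bigcup_{j\in J}B_j$. Since $v$ is primitive, this term vanishes.

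There remain the $r!$ full cycles $0\to j_1\to\dots\to j_r\to0$, all of the
same sign. The change of variables $g_{j_t}=g_0h_1\cdots h_t$ shows that the
integrated operator is
\[
\Pi_\cA^0\prod_{t=1}^r\Theta_{B_{j_t}\cup\dots\cup B_{j_r}} .
\]
The blocks $B_1,\dots,B_r$ are exchangeable, so all these cycles contribute
equally. We apply lemma~\ref{lem:steinitz} to the $2r$ groups, for each
distribution of $I$. This is allowed since $2r\le n^2\le N^2$. We obtain
\[
\Big|\int\Delta(\mathbf g)\av{v,Z(\mathbf g)v}\,d\mathbf g\Big|
=r!\;\EE\Big\langle v,\prod_{t=1}^r\Theta_{B_1\cup\dots\cup B_t}\,v\Big\rangle
\ge r!\,C^{-r}.
\]
Together with~\eqref{eq:Z} and~\eqref{eq:Delta}, this gives
$r!\le n^3(Cn)^r$. Hence $r\le Cn\cdot n^{3/r}$. The last factor is bounded
because $r\ge n/24$.
\end{proof}

\section{Atoms of almost the same order}\label{sec:same}

\subsection{Recoupling}

Let $x,y,z$ be three atoms and let $K\in\Sp(\{x,y,z\})$. The multiplicity space
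of $\Sn K$ in $E_{\{x,y,z\}}$ has a basis of eigenvectors of
$\Gamma_{\{x,y\}}$, indexed by $k=k_-,k_-+2,\dots,k_+$, where
\begin{equation}\label{eq:range}
k_-=\max(|n_x-n_y|,|K-n_z|),\qquad k_+=\min(n_x+n_y,K+n_z).
\end{equation}
We use the following classical fact: \emph{in this basis $\Gamma_{\{y,z\}}$ is
tridiagonal, and all its entries adjacent to the diagonal are nonzero}. This is
the three-term recurrence for the $6j$-symbols~\cite{SG}.

\begin{lem}\label{lem:recouple}
Suppose that $\Sp(\{y,z\})$ has at most $p$ elements. Then every real
$\tau\in[k_-,k_+]$ is within $3p$ of an element of $\Sp(\{x,y\})$.
\end{lem}

\begin{proof}
Contracting $\Pi^K_{\{x,y,z\}}v$ with a suitable linear form gives a nonzero
vector $u$ in the multiplicity space. Its support is contained in
$\Sp(\{x,y\})$, and $f(\Gamma_{\{y,z\}})u=0$ for a polynomial $f$ of degree $q$
with $1\le q\le p$.

Suppose that some basis index is more than $p$ steps away from the support of
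$u$. Let $j$ be a nearest index in the support. Let $j'$ be the index $q$ steps
from $j$ towards the given one. Every other index in the support is more than
$q$ steps from $j'$. So the coordinate $j'$ of $f(\Gamma_{\{y,z\}})u$ is a
nonzero multiple of $u_j$, which is a contradiction. Thus $\tau$ is within
$2p+1\le3p$ of the support.
\end{proof}

\subsection{Reduction of the order}

From now on $\eps=1/100$ and $m=n/10$.

\begin{lem}\label{lem:step}
There are absolute constants $C_0$ and $n_0$ such that the following holds for
$n\ge n_0$. Let $v$ be a primitive tensor whose atoms are
\begin{itemize}
\item an atom $e$ of order at most $n$;
\item at most one atom $b$, of order at most $m$;
\item at least $C_0n$ other atoms, called regular, with orders in
$[(1-\eps)n,n]$.
\end{itemize}
Then two regular atoms can be fused into an atom $h$ of order in
$[(1-\eps)m,m]$ in such a way that, if $b$ is present, $\Sp(\{b,h\})$ contains
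an integer at most $m$.
\end{lem}

\begin{proof}
We choose $C_0\ge1000$ in step~2, and then take $n_0$ large. It is enough to
find $h$ after fusions that involve neither $b$ nor the two atoms forming $h$.

\emph{Step 1: fixing the number of atoms.} Put $N=\lceil C_0n\rceil$. While the
set $X$ of regular atoms has more than $N$ elements, we fuse one of them with
$e$, keeping the order of $e$ at most $n$. This is possible. Otherwise $X$
would lean on $e$, and lemma~\ref{lem:koszul} would give
$\min\Sp(X\cup\{e\})>N$, whereas this spectrum is $\{n_b\}$ or $\{0\}$. So we
may assume that there are exactly $N$ regular atoms.

\emph{Step 2: removing large spectra.} Put $p=\lfloor\eps m/12\rfloor$ and
$t=\lceil N/1000\rceil$. Whenever a set of two or three regular atoms has more
than $p$ elements in its spectrum, more than $p/2$ of these elements are at
least $p/2$. We fuse the set, choosing among those elements an order that we
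have so far used least often. The new atom is not counted as regular.

Suppose that this can be done $t$ times. The $t$ new atoms have orders in
$[p/2,3n]$, and each order occurs at most $1+2t/p$ times among them. Also
$n\le t\le n^2$ for large $n$. So proposition~\ref{prop:many} applies, with
$3n$ in place of $n$ and with an absolute constant $A$ that does not depend on
$C_0$. It gives $t\le3C_An$, which is false if $C_0$ is large enough.

Hence the process stops earlier. From then on,
\begin{equation}\label{eq:small}
|\Sp(Y)|\le p\quad\text{for every set $Y$ of two or three regular atoms.}
\end{equation}

\emph{Step 3: averaging.} The set $X$ of remaining regular atoms has at least
$N/2$ elements. The orders of the other atoms add up to at most
$3nt+2n\le Nn/250$, so this number bounds $\Sp(X)$. Both facts will remain true
once $h$ is formed.

The operator $\Gamma_Y-\sum_{a\in Y}\Gamma_{\{a\}}$ is a sum over the pairs in
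$Y$. Taking $\|v\|=1$, the average of $\av{v,\Gamma_Yv}$ over the $s$-element
subsets $Y\subset X$ is therefore at most
\[
s\,n(n+2)+\frac{s(s-1)}{|X|(|X|-1)}\av{v,\Gamma_Xv}\le(s+0.002)\,n^2
\qquad(s\le4).
\]
So some four regular atoms have an integer $\le(2+\eps)n$ in their spectrum,
and some two regular atoms have an integer $\le1.5n$ in theirs.

\emph{Step 4: construction of $h$.} Take regular atoms $a,a',c,c'$ and
$K\le(2+\eps)n$ in their spectrum. Provisionally fuse $a,a'$ into an atom $x$,
keeping $K\in\Sp(\{x,c,c'\})$. For the triple $(x,c,c')$,
formula~\eqref{eq:range} gives $k_-\le(1+2\eps)n$ and $k_+\ge(1-\eps)n$. By
lemma~\ref{lem:recouple} and~\eqref{eq:small}, there is
\[
K'\in\Sp(\{a,a',c\})\quad\text{with}\quad|K'-n|\le3\eps n .
\]
Now undo this fusion. For the triple $(a,a',c)$ and this $K'$, we have
$k_-\le4\eps n$ and $k_+\ge n$. Apply lemma~\ref{lem:recouple} with
$\tau=(1-\eps/2)m$, and recall that $3p\le\eps m/4$. We find that $a,a'$ can be
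fused into an atom $h$ with
\[
(1-\eps)m\le n_h\le(1-\eps/4)m .
\]

\emph{Step 5: coupling with $b$.} Suppose that $b$ is present. In the new
tensor, choose regular atoms $c,c'$ with an integer $\le1.5n$ in their
spectrum. Provisionally fuse $b,h$ into an atom $x$ so that this remains true.
Then $\Sp(\{x,c,c'\})$ contains some $K\le1.7n$. For the triple $(x,c,c')$ we
have $k_-\le n$ and $k_+\ge(1-\eps)n$. Lemma~\ref{lem:recouple} gives
$K'\in\Sp(\{b,h,c\})$ with $|K'-n|\le2\eps n$.

For the triple $(b,h,c)$ and this $K'$,
\[
k_-\le\max(|n_b-n_h|,3\eps n)\le(1-\eps/4)m .
\]
Moreover $\Sp(\{h,c\})$ has at most $p$ elements, by~\eqref{eq:small} applied
to $\{a,a',c\}$. Lemma~\ref{lem:recouple} with $\tau=k_-$ gives an element of
$\Sp(\{b,h\})$ which is at most $m$.
\end{proof}

Let $T(n)$ be the largest number of atoms of a primitive tensor whose orders
are all at most $n$ and, with at most one exception, at least $(1-\eps)n$.

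\begin{prop}\label{prop:T}
We have $T(n)\le Cn$.
\end{prop}

\begin{proof}
Let $n\ge n_0$ and let $v$ be such a tensor, with $d$ atoms. Call $e$ the
exceptional atom, or any atom if there is no exception. Apply
lemma~\ref{lem:step} repeatedly. The first atom $h$ becomes $b$. Each later $h$
is fused with $b$ into a new atom $b$ of order at most $m$. We stop when fewer
than $C_0n$ regular atoms remain. By then we have produced $h_1,\dots,h_j$,
with $2j>d-1-C_0n$.

Suppose $j\ge1$, and perform on $v$ only the fusions which create the $h_i$.
The spectrum of $\{h_1,\dots,h_j\}$ contains an integer at most $m$. So the
complement of this set can be fused into one atom of order at most $m$. The
result is primitive, whence $j+1\le T(m)$. Therefore
\[
T(n)\le2\,T(n/10)+C_0n+1\qquad(n\ge n_0).
\]
For $n<n_0$ we have $T(n)\le D(n_0)<\infty$, and $T(n)=0$ for $n<1$. The
proposition follows by induction.
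\end{proof}

\section{Degree bounds}\label{sec:main}

\subsection{A single binary form}

\begin{thm}\label{thm:one}
There is an absolute constant $C$ such that, for every integer $n\ge1$, the
algebras $\inv{\Sn n}$ and $\cov{\Sn n}$ are generated in degree at most $Cn$.
The same bound holds for every space of binary forms whose orders all lie in
$[0.99\,n,n]$. For $n\ge3$, every homogeneous basis of $\inv{\Sn n}$ contains
an element of degree at least $n-1$.
\end{thm}

\begin{proof}
Consider an element of degree $d$ and order $k$ in a minimal multihomogeneous
basis of $\cov V\simeq\inv{V\oplus\Sn1}$. Lemma~\ref{lem:polar} gives a
primitive tensor with $d$ atoms of orders in $[0.99\,n,n]$ and $k$ further
atoms of order $1$. Any two of the latter have spectrum $\{2\}$, so the tensor
is symmetric in them. We can therefore fuse them into atoms of order $n$ and at
most one atom of smaller order. Hence $d\le T(n)\le Cn$.

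The lower bound is classical. The form $x^{n-1}y+y^n$ has nonzero discriminant,
so some generator $f$ does not vanish on it. By invariance under the diagonal
torus, $f(sx^{n-1}y+ty^n)$ is a combination of monomials $s^it^j$ with
$i(n-2)=jn$. Hence $\deg f\ge(2n-2)/\gcd(n,n-2)\ge n-1$.
\end{proof}

\subsection{Arbitrary systems of binary forms}

\begin{thm}\label{thm:all}
There is an absolute constant $C$ with the following property. For every space
$V$ of binary forms of orders at most $n$, the algebra $\cov V$ is generated by
covariants satisfying
\[
\text{degree}+\text{order}\le Cn\log(2n).
\]
In particular $\inv V$ is generated in degree at most $Cn\log(2n)$. Conversely,
for every integer $n\ge2$ there is such a space $V$ for which $\inv V$ needs a
generator of degree at least $n(\log_2n-2)$.
\end{thm}

\begin{proof}
By lemma~\ref{lem:polar} applied to $V\oplus\Sn1$, the upper bound will follow
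from $D(n)\le Cn\log(2n)$. Let $v$ be a primitive tensor with orders at most
$n$. Divide its atoms into one class with orders at most $n/2$, and at most
$70$ classes each with orders in an interval $[(1-\eps)\ell,\ell]$, where
$\ell\le n$. For the first class put $\ell=n/2$.

Fix a nonempty class $X$. Starting from one of its atoms, fuse further atoms of
$X$ into it one at a time, keeping the order between $1$ and $\ell$, for as
long as possible. Let $X_0$ be the set of atoms used. Then either
$X\setminus X_0$ leans on the fused atom, or it has only one element. By
proposition~\ref{prop:lean},
\[
|X\setminus X_0|\le2\Lambda(n)+n+1.
\]

In the original tensor, $\Sp(X_0)$ contains an integer at most $\ell$. So we
can fuse $\cA\setminus X_0$ into one atom of order at most $\ell$. This shows
that $|X_0|\le D(n/2)$ for the first class, and that $|X_0|\le T(\ell)\le Cn$
for the others. Adding up the classes, we get
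\[
D(n)\le D(n/2)+Cn\log(2n),
\]
and the upper bound follows.

For the lower bound we use Stroh's perpetuants~\cite{Str,KP}. Take
$s=\lfloor\log_2n\rfloor+1$ atoms of order $n$, and let $w=2^{s-1}-1<n$. Every
translation-invariant form of degree $w$ is then a covariant. Define a linear
form $F$ on these covariants by
\[
F\Big(\big(\textstyle\sum t_az_a\big)^w\Big)=\displaystyle\prod_S\ \sum_{a\in S}t_a
\qquad\Big(\sum t_a=0\Big),
\]
where $S$ runs over the nonempty subsets of $\{1,\dots,s-1\}$. On the
hyperplane $\sum_St_a=0$, we may scale the $t_a$ inside and outside $S$
separately. This shows that $F$ annihilates all products of a covariant of $S$
and a covariant of its complement. So $\Sn n^{\oplus s}$ has an irreducible
covariant of order $sn-2w$. It corresponds to an irreducible invariant of
$\Sn n^{\oplus s}\oplus\Sn1$ of degree $s+sn-2w\ge n(\log_2n-2)$.
\end{proof}

\begin{rem}
The two theorems settle the order of growth, but not the best constants. The
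constants given by our proofs are very large. For small $n$ the theorems do not
replace the computations of~\cite{Oli,LO}.
\end{rem}

\appendix

\section{A Steinitz lemma for invariant tensors}

The lemma of Steinitz~\cite{Ste} orders bounded vectors of sum zero so that
their partial sums stay bounded. We need an analogue for tensors in which the
proportion of good orderings is at least exponential in the number of factors.
The bias $w_a$ used below is modelled on the self-balancing walk of
Alweiss--Liu--Sawhney~\cite{ALS}.

\begin{lem}\label{lem:steinitz}
Consider $2r$ finite-dimensional unitary $\SU$-modules whose irreducible
components have order at most $N$, where $2r\le N^2$. Let $v$ be an invariant
unit vector in their tensor product, and put
$\Theta_S=\sum_ke^{-k/N}\Pi_S^k$. Let $a_1,\dots,a_r$ be a uniformly random
sequence of distinct indices, and let $S_t=\{a_1,\dots,a_t\}$. Then
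\[
\EE\,\av{v,\Theta_{S_1}\cdots\Theta_{S_r}v}\ge C^{-r}.
\]
\end{lem}

\begin{proof}
Since $\Theta_{S_t}\ge e^{-t}$, we may assume that $r$ is large.

\emph{Step 1: notation.} Let $J_a=(J_a^1,J_a^2,J_a^3)$ be the Hermitian
generators on the factor $a$. We normalize them so that, for a unit vector
$\theta\in\mathbb R^3$, the operator $\theta\cdot J$ has eigenvalues
$-k/N,\dots,k/N$ on $\Sn k$. Then $\|\theta\cdot J_a\|\le|\theta|$, and
$[J^1,J^2]=i\hbar J^3$ (and cyclically) with $\hbar=2/N$. Note that
$2r\hbar^2\le4$. Put
\[
J_S=\sum_{a\in S}J_a,\qquad x_S=(J_S\cdot J_S)^{1/2}.
\]
On the range of $\Pi_S^k$ we have $x_S\ge k/N$.

Fix a set $S$ whose complement has $m\ge1$ elements. In steps 1 and 2, the
index $a$ runs over this complement. For $|\theta|\le1/2$ define the commuting
operators
\[
X=\theta\cdot J_S,\quad Y_a=\theta\cdot J_a,\quad
\psi=\prod_a(1-Y_a^2),\quad \psi_a=\prod_{a'\ne a}(1-Y_{a'}^2).
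\]
We have $\psi_a=\psi+\psi_aY_a^2\le\frac43\psi$. Let $f(s)=\max(0,1/4-s)^2$,
always evaluated at $s=|\theta|^2$, and put
\[
D_S=\int f\,\psi\,d\theta,\qquad U_S=\int f\,\psi X^2\,d\theta .
\]
These operators are positive and $\SU$-invariant, and $D_S\le1$.

Let $\xi\ne0$ be an invariant vector with $x_S\xi=x\xi$, and write
$\av L=\re\av{\xi,L\xi}$. All the operators in steps 1 and 2 preserve the
eigenspace $x_S=x$, and norms are taken on that eigenspace. Put
\[
\mu=\frac1{24(1+x)},\qquad w_a=1-\mu\Big(J_S\cdot J_a+\frac{x^2}m\Big).
\]
We have $\|J_S\cdot J_a\|\le3x$. By invariance,
$\sum_a(J_S\cdot J_a)\xi=-x^2\xi$, so also $x^2/m\le3x$. Hence
\begin{equation}\label{eq:w}
\tfrac34\le w_a\le\tfrac54,\qquad\sum_aw_a\xi=m\xi .
\end{equation}
The operator $w_a$ commutes with $\psi_a$ and with $J_S+J_a$. We claim that
\begin{align}
\Big|\sum_a\av{w_aD_{S\cup\{a\}}}-m\av{D_S}\Big|&\le C\av{D_S},\label{eq:D}\\
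\sum_a\av{w_aU_{S\cup\{a\}}}&\le(m+C)\av{U_S}+(C-\mu x^2)\av{D_S}.\label{eq:U}
\end{align}

\emph{Step 2: proof of the claim.} Put
$Q=\sum_a\psi_aY_a^2=-\frac12\,\theta\cdot\nabla\psi$. Integration by parts
gives
\begin{equation}\label{eq:parts}
\begin{aligned}
\int f\av Q&=\frac12\int(3f+2sf')\av\psi\le\frac32\av{D_S},\\
\int f\av{QX^2}&=\frac12\int(5f+2sf')\av{\psi X^2}.
\end{aligned}
\end{equation}

For a Hermitian operator $H$ and a vector $\zeta$ we have
\[
\av{\zeta,w_aH^2\zeta}=\av{w_aH\zeta,H\zeta}+\av{[H,w_a]\zeta,H\zeta}.
\]
By~\eqref{eq:w}, the real part of this number lies between
$-\|[H,w_a]\zeta\|^2$ and $2\|H\zeta\|^2+\|[H,w_a]\zeta\|^2$. We use this with
$\zeta=\psi_a^{1/2}\xi$, and with $H=Y_a$ or $H=Y_aX$. The commutator
$[Y_a,w_a]=-[X,w_a]$ has norm at most $\hbar$, and
$[Y_aX,w_a]=Y_a[X,w_a]+[Y_a,w_a]X$. Since $m\hbar^2\le4$, we obtain
\begin{align}
-C\av\psi\le\sum_a\av{w_a\psi_aY_a^2}&\le2\av Q+C\av\psi,\label{eq:a}\\
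\sum_a\av{w_a\psi_aY_a^2X^2}&\le2\av{QX^2}+C\av{\psi(1+X^2)}.\label{eq:b}
\end{align}
Now~\eqref{eq:w} gives
$\sum_a\av{w_a\psi_a}=m\av\psi+\sum_a\av{w_a\psi_aY_a^2}$. So~\eqref{eq:D}
follows from~\eqref{eq:a} and~\eqref{eq:parts}.

For~\eqref{eq:U}, we expand the square in
$U_{S\cup\{a\}}=\int f\,\psi_a(X+Y_a)^2$. The term in $Y_a^2$ is bounded
by~\eqref{eq:a}. The term in $X^2$ gives $m\av{\psi X^2}$ plus the left side
of~\eqref{eq:b}. The cross term is
\begin{equation}\label{eq:cross}
2\Big(1-\frac{\mu x^2}m\Big)\sum_a\av{\psi_aXY_a}
-2\mu\sum_a\av{(J_S\cdot J_a)\psi_aXY_a}.
\end{equation}
Since $\sum_aY_a\xi=-X\xi$, we have
\[
\sum_a\av{\psi_aXY_a}=-\av{\psi X^2}+\sum_a\av{\psi_aXY_a^3}.
\]
So the first part of~\eqref{eq:cross} is at most $\av{Q(1+X^2)}$.

For the second part, write $\{\,,\}$ for the anticommutator. The Hermitian part
of $(J_S^iX)(J_a^iY_a)$ is
\[
\tfrac14\{J_S^i,X\}\{J_a^i,Y_a\}+\tfrac14[J_S^i,X][J_a^i,Y_a].
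\]
The product of commutators has norm at most $\hbar^2x$, so these products
contribute at most $C\av\psi$ in total. Next,
$\sum_a\psi_a\{J_a^i,Y_a\}=-\partial_i\psi$. After multiplication by $f$ and
integration by parts, the anticommutators contribute
\[
\frac\mu2\sum_i\int f\,\av{\{J_S^i,X\}\,\partial_i\psi}
=-\mu x^2\av{D_S}-2\mu\int f'\av{\psi X^2}.
\]

We collect the terms and use~\eqref{eq:parts}, noting that $\av{QX^2}$ appears
with total coefficient $3$. We obtain the right side of~\eqref{eq:U} plus
\[
\int(3s-2\mu)f'\,\av{\psi X^2}.
\]
For $s\ge1/8$ the integrand is nonpositive, and for $s\le1/8$ we have
$|f'|\le16f$. So this integral is at most $C\av{U_S}$, which
proves~\eqref{eq:U}.

\emph{Step 3: iteration.} We now work on the space of invariant vectors, and
regard $w_a$ as an operator on it by reading $x$ as $x_S$. For a sequence
$a_1,\dots,a_t$ put
\[
W_t=\prod_{l=1}^t\frac{w_{a_l}}{2r-l+1},
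\]
where $w_{a_l}$ is formed with respect to $S_{l-1}$. The operator $w_{a_l}$ is
an invariant operator on the factors in $S_l$. It follows that the $w_{a_l}$
and the $x_{S_l}$ all commute, and that $W_t$ commutes with $D_{S_u}$ and
$U_{S_u}$ for $u\ge t$. Summing over all sequences of $t$ distinct indices, put
\begin{gather*}
d_t=\sum\av{v,W_tD_{S_t}v},\qquad u_t=\sum\av{v,W_tU_{S_t}v},\\
\gamma_t=\sum\av{v,W_t\,x_{S_t}D_{S_t}v}.
\end{gather*}

Apply~\eqref{eq:D} and~\eqref{eq:U} to the components of $W_t^{1/2}v$ in the
eigenspaces of $x_{S_t}$. For $t<r$ we have $r<m\le2r$. Also
$\mu x^2\ge(x-1)/24$. Thus
\[
|d_{t+1}-d_t|\le\frac Crd_t,\qquad
u_{t+1}\le\Big(1+\frac Cr\Big)u_t+\frac Crd_t-\frac{\gamma_t}{48r}.
\]
Since $r$ is large, all the $d_t$ are within a constant factor of $d_0$. As
$u_0=0$, we get $u_t\le Cd_0$. Summing the second inequality and using
$u_r\ge0$ gives
\[
\sum_{t<r}\gamma_t\le Crd_0 .
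\]
Applying~\eqref{eq:D} at the times $t,\dots,r-1$, with the extra commuting
factor $x_{S_t}$, also gives $\sum\av{v,W_r\,x_{S_t}D_{S_r}v}\le C\gamma_t$.

Consider the probability measure which gives to $(a_1,\dots,a_r;k_1,\dots,k_r)$
the mass
\[
d_r^{-1}\av{v,W_rD_{S_r}\Pi_{S_1}^{k_1}\cdots\Pi_{S_r}^{k_r}v}.
\]
On its support $k_r\le k_{r-1}+N$. So the preceding bounds show that
$\sum_tk_t/N$ has expectation at most $Cr$. By Jensen's inequality,
\[
\sum\av{v,W_rD_{S_r}\Theta_{S_1}\cdots\Theta_{S_r}v}\ge d_r\,e^{-Cr}.
\]
Finally $D_{S_r}\le1$, $W_r\le(5/4)^r\,r!/(2r)!$ and
$d_0\ge(3/4)^{2r}\int f$. Since there are $(2r)!/r!$ sequences, the lemma
follows.
\end{proof}

\section{A norm estimate}

We write $\|\cdot\|_q$ for the Schatten norms of matrices. We use the
Hausdorff--Young inequality for compact groups~\cite{Kun},
\cite[\S31]{HR} in the following form. If $\rho_k$ is the representation of
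$\SU$ on $\Sn k$ and $\phi(g)=\sum_k(k+1)\tr(\Phi_k\rho_k(g))$, then
\begin{equation}\label{eq:HY}
\int|\phi|^6\,dg\le\Big(\sum_k(k+1)\|\Phi_k\|_{6/5}^{6/5}\Big)^5 .
\end{equation}
The expansion of $\Psi$ below is an elementary case of the uniform smoothness
of the Schatten norms~\cite{BCL}.

\begin{lem}\label{lem:norm}
Let $I$ be a set of $12r$ atoms of orders at most $n$. Let $N_k$ be the number
of atoms of order $k$, and put $\eta=\max_kN_k/(k+1)$. With $g_0=1$, let
\[
\Sigma(g_1,\dots,g_r)=\sum_\sigma\bigotimes_{i\in I}\rho_{n_i}(g_{\sigma(i)}),
\]
where $\sigma$ runs over the maps $I\to\{0,\dots,r\}$ that take each nonzero
value exactly six times. Then the operator norm of $\Sigma$ satisfies
\[
\int\|\Sigma\|\,dg_1\cdots dg_r\le C^r(\eta r^5+nr^3)^r .
\]
\end{lem}

\begin{proof}
Put $d=12r$. For a family $B=(B_i)_{i\in I}$ of endomorphisms of the
$\Sn{n_i}$, put $b_i=\|B_i\|_6$ and $\Psi(B)=\sum b_i^6$. Suppose that
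$\Psi(B)\le d$. Then $\sum b_i^l\le d$ for $0\le l\le6$. Define
\[
\phi(g)=\sum_i\tr\big((B_i^*B_i)^2B_i^*\rho_{n_i}(g)\big).
\]
We have $\|(B_i^*B_i)^2B_i^*\|_{6/5}=b_i^5$. Apply~\eqref{eq:HY}, together with
H\"older's inequality over the atoms of each order. This gives
\[
\int|\phi|^6\,dg\le\eta\,\Psi(B)^5\le\eta d^5 .
\]

Define $R(g)>0$ by
\[
R(g)^{-1}=12|\phi(g)|+11\,d^{1/2}(n+1)^{1/6}.
\]
Then $\int R^{-6}\,dg\le\Omega$, where $\Omega=C(\eta r^5+nr^3)$ does not
depend on $B$. Let $|\omega|=R(g)$ and put $\delta=R(g)(n+1)^{1/6}$, so that
$\|\omega\rho_{n_i}(g)\|_6\le\delta\le1/(11\sqrt d)$. Expanding the sixth
powers and using H\"older's inequality for traces, we find
\begin{equation}\label{eq:Psi}
\begin{aligned}
\Psi(B+\omega\rho(g))&\le\Psi(B)+6R(g)|\phi(g)|
+\sum_i\sum_{l=2}^6\binom6lb_i^{6-l}\delta^l\\
&\le\Psi(B)+\tfrac12+57\,d\,\delta^2\le\Psi(B)+1 .
\end{aligned}
\end{equation}

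For $0\le j\le r$, let $\Sigma_j(B)$ be the coefficient of
$\omega_{j+1}^6\cdots\omega_r^6$ in
\[
\bigotimes_{i\in I}\Big(1+B_i+\sum_{l>j}\omega_l\,\rho_{n_i}(g_l)\Big).
\]
We prove by descending induction on $j$ that
\[
\Psi(B)\le j\quad\Longrightarrow\quad
\int\|\Sigma_j(B)\|\,dg_{j+1}\cdots dg_r\le e^d\,\Omega^{r-j}.
\]
For $j=r$ the norm is at most $\prod(1+b_i)\le e^d$.

For $j<r$, fix $g=g_{j+1}$. By Cauchy's formula, $\Sigma_j(B)$ is the average
of $\omega^{-6}\,\Sigma_{j+1}(B+\omega\rho(g))$ over the circle
$|\omega|=R(g)$. By~\eqref{eq:Psi}, the induction hypothesis applies at each
point of this circle. Integrating first in $g_{j+2},\dots,g_r$ and then in $g$
gives the claim. The lemma is the case $j=0$ and $B=0$, since
$\Sigma=\Sigma_0(0)$.
\end{proof}

\end{document}
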